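\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Mch}{M_{\rm Ch}}

\begin{document}

\title{Nonlinear Bounce of Collapsing Stars\\ near the Chandrasekhar Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
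\maketitle

\begin{abstract}
For the Euler--Poisson system with $\gamma=4/3$ and mass slightly above the Chandrasekhar mass, we prove that arbitrarily small smooth radial perturbations reverse the Goldreich--Weber collapse. The star contracts by an arbitrarily large factor, bounces without forming a shock, and expands for all time. We also prove that the only classical radial solutions which collapse while staying close to the Goldreich--Weber profile are the homologous ones.
\end{abstract}

\blfootnote{2020 \textit{Mathematics Subject Classification.} Primary 35Q31, 35Q85, 35L80, 35B35.}
\blfootnote{Keywords. Euler--Poisson equations, Lane--Emden stars, Goldreich--Weber collapse, Physical vacuum, Adiabatic invariant, Normal form}

\section{Introduction}

An inviscid gas moving under its own Newtonian gravity obeys the Euler--Poisson system
\begin{equation}\label{EP}
\begin{split}
\partial_t\rho+\nabla\cdot(\rho\mathbf u)&=0,\\
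\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla p&=-\rho\nabla\Phi,\\
\Delta\Phi&=4\pi\rho,
\end{split}
\end{equation}
for the density $\rho$, the velocity $\mathbf u$ and the potential $\Phi$ on $\R^3$. We take the polytropic pressure $p=K\rho^\gamma$. For $6/5<\gamma<2$ there are compactly supported spherical equilibria, the Lane--Emden stars \cite{Ch}. Classical solutions conserve the energy
\begin{equation}\label{physE}
\int\Big(\frac12\rho|\mathbf u|^2+\frac{p}{\gamma-1}\Big)dx-\frac1{8\pi}\int|\nabla\Phi|^2dx .
\end{equation}
If a star is dilated by a factor $\lambda$ at fixed mass, its internal energy is multiplied by $\lambda^{3-3\gamma}$ and its gravitational energy by $\lambda^{-1}$. The exponent $\gamma=4/3$ is therefore critical. The Lane--Emden stars are stable for $\gamma>4/3$ \cite{Lin,Rein}. Jang \cite{J0,J} proved that they are nonlinearly unstable for $6/5\le\gamma<4/3$, and in \cite{J} she proposed the rigorous study of gravitational collapse as a further problem. See \cite{LW} for general pressure laws, and \cite{DLTY,CCL} for expanding solutions near unstable stars.

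Several families of collapsing solutions are now known for $1\le\gamma<4/3$ \cite{GHJ1,GHJ2,GHJS1}. One of them, the isothermal Larson--Penston solution, has been proved stable under radial perturbations \cite{GHJS2}. In these constructions the collapsing star does not start near a Lane--Emden star.

Collapse from the vicinity of an equilibrium is known at the critical exponent $\gamma=4/3$, which models the cores of massive stars and relativistic white dwarfs. Here all Lane--Emden stars have the same mass, the Chandrasekhar mass $\Mch$. For each mass slightly above $\Mch$, Goldreich and Weber \cite{GW} found solutions that keep a fixed shape, close to the Lane--Emden shape, and shrink to a point in finite time; see also \cite{Ma1,FL}. Chen and Lin \cite{CL} recently built collapsing white dwarfs on these profiles. The time-reversed, expanding solutions are nonlinearly stable in the senses made precise by Had\v zi\'c and Jang \cite{HJ} and by Had\v zi\'c, Jang and Lam \cite{HJL}. For the collapsing solutions, it is known from linear theory that sound waves grow relative to the radius of the star \cite{GW,LG,CL}. To our knowledge the nonlinear outcome has not been determined.

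The purpose of this article is to show that these waves stop the collapse. The reason is simple to state. A wave trapped in a slowly contracting star conserves its action $\cJ$, and its frequency grows like $\lambda^{-3/2}$. So one expects the energy to be approximately
\begin{equation}\label{effective}
\frac12\lambda_t^2-\frac{\delta}{\lambda}+\frac{\cJ}{\lambda^{3/2}},
\end{equation}
where $\delta>0$ measures the excess of mass over $\Mch$. However small $\cJ>0$ is, the last term wins as $\lambda\to0$. Support by wave pressure is a familiar idea in astrophysics \cite{De,MZ}. The difficulty is to justify it for a quasilinear hyperbolic system with a vacuum boundary, where the amplified wave could break before it reverses the motion.

In the next section we pass to Lagrangian coordinates, separate the size of the star from its shape, and state the results.

\section{Lagrangian formulation and Main result}

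\subsection{The Goldreich--Weber stars}

From now on $\gamma=4/3$, the flow is spherically symmetric, and units are chosen so that $K^3=\pi$. We label particles by a reference density $w(r)^3/\pi$ on the unit ball. The particle with label $x$, $|x|=r$, is at $\xi(t,r)x$, and the density there is $w^3/(\pi J)$ with $J=\xi^2(\xi+r\xi_r)$. As in \cite{J}, the system \eqref{EP} becomes
\begin{equation}\label{xi}
\xi_{tt}+\cG(\xi)=0,\qquad
\cG(\xi)=\frac{\xi^2}{rw^3}\,\partial_r\big(w^4J^{-4/3}\big)+\frac{g}{\xi^2},\qquad
g(r)=\frac4{r^3}\int_0^rw^3s^2ds .
\end{equation}
A \emph{classical solution} is a $C^2$ function of $(t,r^2)$, for $0\le r\le1$, that solves \eqref{xi} and has $\xi>0$ and $J>0$.

For small $\delta\ge0$ we take $w=w_\delta$, where
\begin{equation}\label{profile}
w''+\frac2rw'+w^3=\frac34\delta,\qquad w'(0)=0,\qquad w(1)=0,\qquad w>0\ \text{ on }[0,1).
\end{equation}
The function $w_0$ is the Lane--Emden profile, and $w_0'(1)<0$. The family $w_\delta$ is obtained by perturbing the initial value problem at $r=0$ and rescaling the first zero to $1$. Since the nonlinearity is a polynomial, $w$ is a smooth function of $(r^2,\delta)$ up to $r=1$, with $w'(1)<0$. Thus classical solutions have a physical vacuum boundary in the sense of \cite{CS,JM}. The mass $M(\delta)=g(1)$ satisfies $M(0)=\Mch$ and $M'(0)>0$; see \cite{GW,FL} or the mass expansion in \cite{CL}. So small $\delta>0$ means mass slightly above $\Mch$.

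By \eqref{profile} we have $g=\delta-4w'/r$, and hence $\cG(1)=\delta$. Also $\cG(\lambda\xi)=\lambda^{-2}\cG(\xi)$. Therefore $\xi=\lambda(t)$ is a solution exactly when
\begin{equation}\label{GW}
\lambda^2\lambda_{tt}=-\delta .
\end{equation}
These are the Goldreich--Weber, or homologous, solutions. If $\delta>0$ and $\lambda_t(0)\le0$, they collapse in finite time.

Let $I=\int_0^1w^3r^4dr$ and set
\[
\ip fh=\frac1I\int_0^1fh\,w^3r^4dr,\qquad
V(\xi)=\frac1I\int_0^1\Big(3w^4r^2J^{-1/3}-\frac{w^3r^4g}{\xi}\Big)dr .
\]
We write $\|\cdot\|$ for the norm of this inner product, so that $\|1\|=1$. An integration by parts shows that $\cG$ is the gradient of $V$. The quantity
\[
E=\tfrac12\|\xi_t\|^2+V(\xi)
\]
is conserved and is a positive multiple of \eqref{physE}. Since $V$ is homogeneous of degree $-1$,
\begin{equation}\label{Euler}
\ip{\cG(\xi)}{\xi}=-V(\xi),\qquad V(1)=-\delta .
\end{equation}

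\subsection{Size and shape variables}

Define the size $\lambda$, the shape $\zeta$, and a new time $s$ by
\[
\lambda=\ip\xi1,\qquad \xi=\lambda(1+\zeta),\qquad ds=\lambda^{-3/2}dt .
\]
Put
\[
\beta=\frac{\lambda_s}{\lambda}=\lambda^{1/2}\lambda_t,\qquad v=\zeta_s,\qquad U=(\zeta,v).
\]
Then $\zeta$ and $v$ are orthogonal to $1$, and
\[
\xi_t=\lambda^{-1/2}\big(\beta(1+\zeta)+v\big),\qquad
\xi_{tt}=\lambda^{-2}\Big(v_s+\frac\beta2v+\Big(\beta_s-\frac{\beta^2}2\Big)(1+\zeta)\Big).
\]
Projecting \eqref{xi} onto $1$ and onto its orthogonal complement gives
\begin{align}
\beta_s&=\tfrac12\beta^2-\delta+q(\zeta),\label{beta}\\
\zeta_{ss}+\tfrac12\beta\zeta_s+F(\zeta)+q(\zeta)\zeta&=0,\label{zeta}
\end{align}
where
\[
q(\zeta)=\delta-\ip{\cG(1+\zeta)}1,\qquad
F(\zeta)=\cG(1+\zeta)-\ip{\cG(1+\zeta)}1-\delta\zeta .
\]
On the orthogonal complement of $1$, the map $F$ is the gradient of
\[
\cV(\zeta)=V(1+\zeta)+\delta-\tfrac12\delta\|\zeta\|^2 .
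\]
We have $F(0)=0$, and a direct computation using $g=\delta-4w'/r$ gives
\begin{equation}\label{L}
L:=F'(0)=-\frac{4}{3w^3r^4}\,\partial_r\big(w^4r^4\partial_r\,\cdot\,\big)-3\delta .
\end{equation}
By Lemma \ref{spaces} below, for small $\delta$ this is a positive self-adjoint operator on the orthogonal complement of $1$. For $j\in\mathbb Z$ let $H^j$ be the associated space with norm $\|f\|_j^2=\ip{L^jf}f$, and set
\[
\cH^j=H^{j+1}\times H^j,\qquad \|U\|_j^2=\|\zeta\|_{j+1}^2+\|v\|_j^2 .
\]
Every smooth function of $r^2$ that is orthogonal to $1$ belongs to all the spaces $H^j$.

By scaling we may assume $\lambda(0)=1$. The initial data are then described by a number $\beta_0$ and a pair $U_0=(\zeta_0,v_0)$:
\[
\xi(0)=1+\zeta_0,\qquad \xi_t(0)=\beta_0(1+\zeta_0)+v_0 .
\]
The homologous solutions are those with $U_0=0$. We call
\[
\cJ=\tfrac12\|U_0\|_0^2
\]
the action of the data.

\subsection{Main Result}

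\begin{theorem}\label{main}
For every $R\ge1$ and $\kappa\in(0,1)$ there are $\varepsilon>0$ and $C>0$ with the following property. Suppose that
\begin{equation}\label{hyp}
0\le\delta\le\varepsilon,\qquad |\beta_0|\le\varepsilon,\qquad
0<\|U_0\|_{10}\le\min\{\varepsilon,\,R\|U_0\|_0\},\qquad E\ge0 .
\end{equation}
Then \eqref{xi} has a classical solution with these data for all $t\in\R$. It is unique among solutions for which $U$ is continuous and small in $\cH^{10}$, and it has the following properties.
\begin{enumerate}
\item[(i)] $\|U(t)\|_{10}\le C\varepsilon$ for all $t\in\R$.
\item[(ii)] As $t\to\pm\infty$, the size $\lambda(t)$ is comparable to $\sqrt E\,|t|$ if $E>0$. If $E=0$, it is asymptotic to $(9\delta/2)^{1/3}|t|^{2/3}$.
\item[(iii)] The smallest size $\lambda_*=\min_t\lambda(t)$ is positive, and
\[
(1-\kappa)\cJ\le(\delta+E\lambda_*)\sqrt{\lambda_*}\le(1+\kappa)\cJ .
\]
\end{enumerate}
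\end{theorem}

Formula (iii) is the equation for the turning point of \eqref{effective}. The theorem applies directly to perturbations of the homologous collapse.

\begin{corollary}\label{cor}
Fix any nonzero $U_1\in\cH^{10}$, for instance a smooth one. There is $\varepsilon>0$ such that the following holds. Let $\delta>0$ and $-\varepsilon\le\beta_0\le-\sqrt{2\delta}$, so that $(\beta_0,0)$ are the data of a collapsing Goldreich--Weber star with nonnegative energy. Then for all sufficiently small $\tau\ne0$ the solution with data $(\beta_0,\tau U_1)$ is global and expands linearly as $t\to\infty$. Its smallest size is comparable to $\tau^4/\delta^2$.
\end{corollary}

Here $U_1$ is regarded as a fixed pair of functions from which we subtract the means, since the inner product depends on $\delta$. Note that $\tau\to0$ at fixed mass. Thus the density rises by a factor comparable to $\delta^6\tau^{-12}$, which is as large as we please, before the motion reverses.

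The next theorem places no restriction on high derivatives or on the energy.

\begin{theorem}\label{rigid}
There is $\eta_0>0$ with the following property. Let $0\le\delta\le\eta_0$, and let $\xi$ be a classical solution on $[0,T)$, $T\le\infty$, such that
\[
\sup_{t,r}\big(|\zeta|+|r\zeta_r|\big)\le\eta_0,\qquad \lim_{t\to T}\lambda(t)=0 .
\]
Then $\zeta\equiv0$; that is, $\xi$ is a Goldreich--Weber solution.
\end{theorem}

Finally, a star with supercritical mass and negative energy can bounce any prescribed number of times.

\begin{theorem}\label{negative}
Fix $R\ge1$, $p_0\in\R$ and $j_0>0$ with $\frac12p_0^2-1+j_0<0$. Consider a sequence of data with
\[
\delta\to0^+,\qquad \beta_0/\sqrt\delta\to p_0,\qquad \cJ/\delta\to j_0,\qquad \|U_0\|_{10}\le R\|U_0\|_0 .
\]
For every $T>0$, the solutions eventually have $E<0$ and exist for $|t|\le T/\sqrt\delta$. Moreover $\lambda(\tau/\sqrt\delta)$ converges uniformly on $|\tau|\le T$ to the solution of
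\[
\Lambda''=-\Lambda^{-2}+\tfrac32j_0\Lambda^{-5/2},\qquad \Lambda(0)=1,\qquad \Lambda'(0)=p_0,
\]
which is positive and periodic (possibly constant).
\end{theorem}

\begin{remark}
For fixed $\delta$, the strict forms of the inequalities \eqref{hyp} define an open set of data. The closure of this set contains the Goldreich--Weber data of Corollary \ref{cor}. So the bounce is a stable phenomenon, while by Theorem \ref{rigid} smooth collapse along the Goldreich--Weber profile is confined to the homologous family. This is opposite to the behavior of the Larson--Penston collapse \cite{GHJS2}. The bounce involves no shock, no rotation and no stiffening of the pressure law.
\end{remark}

\begin{remark}
Our results are limited to radial flows with $\gamma=4/3$ and mass near $\Mch$; they say nothing about $6/5<\gamma<4/3$. The admissible range of masses in Theorem \ref{main} depends on $R$. At fixed mass, perturbations of very high frequency may well break before the bounce. For them we only have Theorem \ref{rigid}.
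\end{remark}

The proof has three parts. First, a corrected contraction rate is monotone in time, and this gives a universal bound for $\int\|U\|_0\,ds$. The variables $(\lambda,\beta,s)$ and this monotonicity are modeled on the study of total collision in celestial mechanics \cite{Mc}.

Second, we construct high-order energies from powers of the full linearized operator $F'(\zeta)$. Its symmetry removes the loss of derivatives, including the loss at the vacuum boundary. Moreover, all these energies grow at the same rate $\lambda^{-1/2}$ at the linear level, which matters because the collapse phase may be arbitrarily long. For the function spaces we use Makino's observation \cite{Ma2} that the center and the vacuum boundary behave like the origin of a higher-dimensional space.

Third, the bound for $\int\|U\|_0\,ds$ is not small, so the energy method alone does not exclude breaking. We show that the acoustic frequencies are asymptotically proportional to $n+\frac{11}4$. Consequently three high modes are never in resonance, and their interaction can be removed by a cubic correction of the energy. This step follows the ideas of normal forms and modified energies \cite{Sh,Del,HITW}. No nonresonance condition on the low modes is needed.

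Section \ref{s3} treats the function spaces and the frequencies. Section \ref{s4} contains the low-order estimates and the proof of Theorem \ref{rigid}. In Section \ref{s5} we prove the high-order estimates, local existence, and the approximate conservation of the action. The remaining results are proved in Section \ref{s6}.

We write $A_j=\|U\|_j$. Unless stated otherwise, the constants $C$, $c$ and those implied by $\lesssim$ and $O(\cdot)$ are absolute; in particular they are uniform for small $\delta$.

\section{The function spaces and the acoustic frequencies}\label{s3}

Put $y=r^2$ and write $w=(1-y)\tilde w(y)$, where $\tilde w$ is smooth and positive on $[0,1]$, uniformly in $\delta$. We identify a function of $y$ with a function on the sphere
\[
S=\{(X,Y)\in\R^5\times\R^8:\ |X|^2+|Y|^2=1\}
\]
through $y=|X|^2$. In this way we obtain exactly the functions that are invariant under $SO(5)\times SO(8)$. On them the surface measure is a multiple of $y^{3/2}(1-y)^3dy$, and
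\begin{equation}\label{Lap}
\Delta_S=4y(1-y)\partial_y^2+(10-26y)\partial_y .
\end{equation}

\begin{lemma}\label{spaces}
For small $\delta$, the operator $L$ is self-adjoint on the orthogonal complement of $1$, has compact resolvent, and satisfies $L\ge c>0$. For each $j\ge0$, the space $H^j$ consists of the invariant functions in the Sobolev space $H^j(S)$ that are orthogonal to $1$, and the norms are equivalent uniformly in $\delta$. On invariant functions, $\partial_y$ and $y(1-y)\partial_y^2$ are bounded from $H^{j+2}(S)$ to $H^j(S)$.
\end{lemma}

\begin{proof}
The measure $w^3r^4dr$ is a multiple of $\tilde w^3dS$, and \eqref{L} reads
\[
L+3\delta=-\tfrac43\,\tilde w^{-3}\operatorname{div}_S(\tilde w^4\nabla_S\,\cdot\,).
\]
This is a uniformly elliptic operator on $S$ with smooth invariant coefficients, and its kernel consists of the constants. The first two assertions follow from the Poincar\'e inequality and elliptic regularity.

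Away from $y=0$ and $y=1$, $\partial_y$ is a smooth vector field. Near $y=0$ an invariant function is a radial function of $X\in\R^5$, and near $y=1$ it is a radial function of $Y\in\R^8$. For a radial function $f$ on a ball $B\subset\R^d$,
\[
2\frac{\partial f}{\partial(|X|^2)}=\int_0^1t^{d-1}(\Delta f)(tX)\,dt,\qquad
\|h(t\,\cdot)\|_{H^j(B)}\le t^{-d/2}\|h\|_{H^j(B)}\quad(0<t\le1).
\]
Since $t^{d/2-1}$ is integrable, $\partial_y$ is bounded as claimed. The bound for $y(1-y)\partial_y^2$ now follows from \eqref{Lap}.
\end{proof}

The sphere $S$ has dimension $12$, so $H^j(S)$ is an algebra contained in $C^0(S)$ for $j\ge7$. In particular
\begin{equation}\label{N}
N:=\sup_r\big(|\zeta|+|r\zeta_r|\big)\lesssim\|\zeta\|_9 .
\end{equation}
Write $L_\zeta=F'(\zeta)$. The next lemma contains all that the high-order estimates use about the nonlinearity.

\begin{lemma}\label{maps}
There is $\eta>0$ such that, for $0\le\delta\le\eta$, the map $F:H^{j+2}\to H^j$, $j=7,8,9$, is smooth with uniformly bounded derivatives on the ball $\|\zeta\|_{j+2}\le2\eta$. For $\|\zeta\|_{11}\le2\eta$ the operators $L_\zeta$ and $F''(\zeta)[v,\cdot\,]$ are symmetric, and
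\begin{align}
\|F(\zeta)-L\zeta\|_j&\lesssim\|\zeta\|_9\|\zeta\|_{j+2},&&j=8,9,\label{ma}\\
\|(L_\zeta-L)u\|_{i-1}&\lesssim\|\zeta\|_{10}\|u\|_{i+1},&&|i|\le9,\label{mb}\\
\|F''(\zeta)[v,u]\|_{i-1}&\lesssim\|v\|_9\|u\|_{i+1},&&|i|\le8,\label{mc}\\
\|F''(\zeta)[v,v]\|_8&\lesssim\|v\|_9\|v\|_{10}.\label{md}
\end{align}
The bound \eqref{mc} holds for $F''(\zeta)-F''(0)$ with an additional factor $\|\zeta\|_9$.
\end{lemma}

\begin{proof}
In the variable $y$ we have $J=\xi^3+2y\xi^2\xi_y$ and
\[
\cG(\xi)=\xi^2\Big(-\frac83J^{-7/3}\,w\big(5\xi^2\xi_y+4y\xi\xi_y^2+2y\xi^2\xi_{yy}\big)+8w_yJ^{-4/3}\Big)+\frac{\delta-8w_y}{\xi^2}.
\]
Thus $\cG(1+\zeta)$ is a smooth function of $y$, $\delta$ and the three quantities $\zeta$, $\zeta_y$, $y(1-y)\zeta_{yy}$. By Lemma \ref{spaces}, these quantities are bounded in $H^j(S)$ by $\|\zeta\|_{j+2}$, and in $L^\infty$ by $\|\zeta\|_9$. The smoothness of $F$ and the bounds \eqref{ma} and \eqref{md} follow from the Moser product and composition inequalities on $S$ \cite[Chapter 13]{Ta}.

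The two operators are symmetric because they are derivatives of the gradient of $\cV$. The smoothness of $F:H^{10}\to H^8$ gives \eqref{mb} for $i=9$. Symmetry and duality give it for $i=-9$, and interpolation gives the other cases. In the same way, the smoothness of $F:H^9\to H^7$ gives \eqref{mc} and the last assertion.
\end{proof}

Let $\omega_1^2\le\omega_2^2\le\cdots$ be the eigenvalues of $L$, with $\omega_n>0$. Let $\Pi_n$ be the orthogonal projection onto the first $n$ eigenfunctions.

\begin{lemma}\label{freq}
There are $n_0$ and $c_0>0$, independent of small $\delta$, such that
\[
|\omega_i\pm\omega_j\pm\omega_l|\ge c_0\qquad\text{for all }i,j,l>n_0\text{ and all choices of signs.}
\]
\end{lemma}

\begin{proof}
Let $x(r)=\int_0^r(4w/3)^{-1/2}dr'$, $\ell=x(1)$ and $\theta=\pi x/(2\ell)\in[0,\pi/2]$. Then
\[
L+3\delta=-\Big(\frac\pi{2\ell}\Big)^2\frac1\mu\,\partial_\theta(\mu\,\partial_\theta\,\cdot\,),\qquad \mu=w^{7/2}r^4 .
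\]
Near $\theta=0$, $r$ is a smooth odd function of $\theta$. Near $\theta=\pi/2$, $1-r$ is a smooth function of $(\pi/2-\theta)^2$ with nonzero derivative. Hence $\mu=e^{2f}\sin^4\theta\cos^7\theta$, where $f$ is a smooth function of $\sin^2\theta$, uniformly in $\delta$.

We now identify functions of $\theta$ with invariant functions on $S$ through $|X|=\sin\theta$. The surface measure is then a multiple of $\sin^4\theta\cos^7\theta\,d\theta$. Multiplication by $e^f$ shows that $L+3\delta$ is unitarily equivalent to
\[
\Big(\frac\pi{2\ell}\Big)^2\big(-\Delta_S+e^{-f}\Delta_Se^f\big).
\]
The potential is bounded. By \eqref{Lap}, the eigenfunctions of $-\Delta_S$ among invariant functions are polynomials in $|X|^2$, one of each degree $n\ge0$, with eigenvalues $2n(2n+11)$. The min-max principle gives $\omega_n^2=(\pi/2\ell)^2(2n+\frac{11}2)^2+O(1)$, that is,
\[
\omega_n=\frac\pi\ell\Big(n+\frac{11}4\Big)+O\Big(\frac1n\Big).
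\]
So for $i,j,l>n_0$, the number $\frac\ell\pi(\omega_i+\omega_j-\omega_l)$ lies within $O(1/n_0)$ of $\mathbb Z+\frac34$. The sum $\omega_i+\omega_j+\omega_l$ is bounded below. This proves the lemma.
\end{proof}

\section{The low-order energy and rigidity of collapse}\label{s4}

In this section $\xi$ is any classical solution for which the quantity $N$ in \eqref{N} is small. The integrand of $V(1+\zeta)$ is a smooth function of $(\zeta,r\zeta_r)$, with weights $w^4r^2$ and $w^3r^4$. Hardy's inequality at the origin gives $\int w^4r^2\zeta^2dr\lesssim\|\zeta\|_1^2$. So by Taylor's theorem,
\begin{equation}\label{taylor}
\cV(\zeta)=\tfrac12\|\zeta\|_1^2\,(1+O(N)),\qquad \ip{F(\zeta)}\zeta=\|\zeta\|_1^2\,(1+O(N)).
\end{equation}
Applying \eqref{Euler} to $1+\zeta$, we find
\begin{equation}\label{q}
q(\zeta)=\cV(\zeta)+\ip{F(\zeta)}\zeta+\tfrac32\delta\|\zeta\|^2=\tfrac32\|\zeta\|_1^2\,(1+O(N+\delta)).
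\end{equation}
This positive term in \eqref{beta} is the pressure of the waves. Conservation of energy takes the form
\begin{equation}\label{energy}
\tfrac12\beta^2+H=\delta+\lambda E,\qquad
H:=\tfrac12\|v+\beta\zeta\|^2+\cV(\zeta)+\tfrac12\delta\|\zeta\|^2\ge0 .
\end{equation}
Combining it with \eqref{beta}, we obtain
\begin{equation}\label{betas}
\beta_s=\lambda E-H+q .
\end{equation}
The right side oscillates. We remove the oscillation, here and in the wave energy, by setting
\[
Z=\ip\zeta v,\qquad b=\beta+\tfrac34Z,\qquad G=\tfrac12\|v\|^2+\cV(\zeta)+\tfrac14\beta Z .
\]

\begin{lemma}\label{low}
Suppose that $\delta+|\beta|+N+A_0\le\nu$, where $\nu$ is sufficiently small. Then both $G$ and $H$ equal $\frac12A_0^2(1+O(\nu))$, and
\begin{gather}
\beta=b+O(G),\qquad |\beta_s|\lesssim\lambda|E|+G,\label{l1}\\
b_s=\lambda E+\tfrac12G\,(1+O(\nu)),\label{l2}\\
G_s=-\tfrac12\beta G+O\big((|\beta|N+\lambda|E|+G)\,G\big).\label{l3}
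\end{gather}
\end{lemma}

\begin{proof}
The first assertion and \eqref{l1} follow from \eqref{taylor}, \eqref{q} and \eqref{betas}. From \eqref{zeta},
\begin{equation}\label{two}
\frac d{ds}\Big(\frac12\|v\|^2+\cV\Big)=-\frac\beta2\|v\|^2-qZ,\qquad
Z_s=\|v\|^2-\ip F\zeta-\frac\beta2Z-q\|\zeta\|^2 .
\end{equation}
Therefore
\[
b_s=\lambda E-\tfrac12\|v\|^2+\|\zeta\|_1^2+\tfrac34\big(\|v\|^2-\|\zeta\|_1^2\big)+O(\nu G)
=\lambda E+\tfrac14A_0^2+O(\nu G),
\]
which is \eqref{l2}. Similarly,
\[
G_s=-\frac\beta2\Big(\frac12\|v\|^2+\frac12\ip F\zeta+\frac\beta4Z\Big)+\frac{\beta_s}4Z+O(G^2).
\]
Since $\frac12\ip F\zeta-\cV=O(NG)$, this gives \eqref{l3}.
\end{proof}

The next lemma bounds the total nonlinear interaction. The bound does not depend on the length of the time interval, nor on the depth of the collapse.

\begin{lemma}\label{angle}
There is an absolute constant $\Theta_0\ge1$ with the following property. Suppose that $E\ge0$, and that the hypothesis of Lemma \ref{low} holds and $U\ne0$ on an interval of times $s$. If $\nu$ is small enough, then $b$ is increasing on this interval, and
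\[
\int A_0\,ds\le\Theta_0,\qquad \int(\lambda E+A_0^2)\,ds\lesssim\nu .
\]
\end{lemma}

\begin{proof}
By \eqref{l2} we have $b_s\ge\lambda E+G/3$. Since $|b|\lesssim\nu$, this gives the monotonicity and the second bound. By \eqref{l1} and \eqref{l3},
\[
G_s=-\tfrac12bG+O\big((\nu|b|+b_s)G\big).
\]
Hence the angle $\phi=\arctan(b/\sqrt G)$ satisfies
\[
\phi_s=\frac{\sqrt G}{b^2+G}\Big(b_s-\frac{b\,G_s}{2G}\Big)
\ge\frac{\sqrt G}{b^2+G}\Big(b_s+\frac{b^2}4-C\nu(b^2+b_s)\Big)\ge\frac15\sqrt G .
\]
As $|\phi|<\pi/2$, we conclude that $\int\sqrt G\,ds\le5\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By \eqref{two} and Gronwall's inequality, $U$ vanishes either identically or nowhere. Suppose that it vanishes nowhere. Since $\lambda\to0$, \eqref{energy} shows that Lemma \ref{low} applies at late times with $\nu\lesssim\sqrt{\eta_0}$. We consider only such times. Since $\beta$ is bounded and $\log\lambda\to-\infty$, the time $s$ tends to infinity. We claim that
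\begin{equation}\label{claim}
\int^\infty(\lambda|E|+G)\,ds<\infty,\qquad b(s)\le0\ \text{ for large }s .
\end{equation}
Note that the first bound and \eqref{l1} imply
\begin{equation}\label{loglam}
\log\lambda(s)=\int^sb\,ds'+O(1).
\end{equation}

If $E\ge0$, the first bound in \eqref{claim} follows from Lemma \ref{angle}. Since $b$ is increasing, the second follows from \eqref{loglam}.

If $E<0$, then $\delta>0$ by \eqref{energy}, and $\beta^2+G\ge\delta/4$ at late times. By \eqref{l1} and \eqref{l2},
\[
(\lambda b)_s=\lambda(\beta b+b_s)\ge\lambda\big(\beta^2+\tfrac14G-\lambda|E|\big)\ge c\,\delta\lambda
\]
at late times. As $\lambda b$ is bounded, $\lambda$ is integrable. Then \eqref{l2} shows that $G$ is integrable and that $b$ has a limit $b_\infty$. By \eqref{loglam}, $b_\infty\le0$. If $b_\infty=0$, the inequality $\beta^2+G\ge\delta/4$ forces $G\ge c\delta$ for large $s$, which is impossible. So $b_\infty<0$, and \eqref{claim} holds in this case too.

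Now \eqref{l3}, \eqref{claim} and \eqref{loglam} give
\[
\log G(s)\ge\Big(\frac12-C\eta_0\Big)\int^s|b|\,ds'-O(1)\ge\frac14\log\frac1{\lambda(s)}-O(1),
\]
where $O(1)$ depends on the solution. The right side tends to infinity, whereas $G$ is bounded. This contradiction proves the theorem.
\end{proof}

\section{Nonlinear high-order energy estimates}\label{s5}

In this section $\delta\le\eta$ and $A_{10}\le2\eta$, where $\eta$ is the constant of Lemma \ref{maps}, decreased if necessary. We write $F=F(\zeta)$. For $j=9,10$ define
\[
\cE_j=\tfrac12\ip{L_\zeta^jv}v+\tfrac12\ip{L_\zeta^{j-1}F}F,\qquad
Z_j=\ip{L_\zeta^{j-1}F}v,\qquad
G_j=\cE_j+\tfrac14\beta Z_j .
\]
By \eqref{mb}, for $k\le10$ the operator $L_\zeta^k$ maps $H^k$ to $H^{-k}$ and differs from $L^k$ by $O(A_9)$ in norm. Together with \eqref{ma}, this gives
\begin{equation}\label{equiv}
\cE_j=\tfrac12A_j^2\,(1+O(A_9)),\qquad |Z_j|\lesssim A_j^2 .
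\end{equation}

\subsection{The energy inequalities and local existence}

We shall also use the Galerkin system, in which $\zeta$ lies in the range of $\Pi_n$ and $F$ is replaced by $\Pi_nF$ in \eqref{zeta}. The bounds of Lemma \ref{maps} hold for $\Pi_nF$ on this range, uniformly in $n$, because $\Pi_n$ is an orthogonal projection in every $H^j$. For the Galerkin system the energies are defined with $\Pi_nF$ and its derivative. The computation in the next lemma is justified for the Galerkin system. For $j=9$ it is also justified for solutions of \eqref{beta}--\eqref{zeta} that are continuous in $\cH^{10}$.

\begin{lemma}\label{high}
With $\beta_-=\max\{-\beta,0\}$ we have
\begin{equation}\label{h1}
\frac d{ds}\cE_{10}\le C(\beta_-+A_9)\,\cE_{10}.
\end{equation}
If $|\beta|\le\eta$, then
\begin{align}
\frac d{ds}G_{10}&\le-\tfrac12\beta G_{10}+C(A_9+|\beta_s|)\,G_{10},\label{h2}\\
\frac d{ds}G_9&=-\tfrac12\beta G_9+T(U)+O\big((|\beta_s|+|\beta|A_9+A_9^2)A_9^2\big).\label{h3}
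\end{align}
Here $T$ is a homogeneous cubic form on $\cH^9$, which does not depend on time and is bounded uniformly in $\delta$.
\end{lemma}

\begin{proof}
Let a dot denote $d/ds$. We have $\dot F=L_\zeta v$ and $\dot v=-F-\frac12\beta v-q\zeta$. Since $L_\zeta$ is symmetric, the two terms $\pm\ip{L_\zeta^jv}F$ cancel in $\dot\cE_j$, and we obtain
\begin{align*}
\dot\cE_j&=-\tfrac12\beta\ip{L_\zeta^jv}v-q\ip{L_\zeta^jv}\zeta+B_j,\\
\dot Z_j&=\ip{L_\zeta^jv}v-\ip{L_\zeta^{j-1}F}F-\tfrac12\beta Z_j-q\ip{L_\zeta^{j-1}F}\zeta+\ip{(L_\zeta^{j-1})^{\textstyle\cdot}F}v,
\end{align*}
where
\[
B_j=\tfrac12\ip{(L_\zeta^j)^{\textstyle\cdot}v}v+\tfrac12\ip{(L_\zeta^{j-1})^{\textstyle\cdot}F}F .
\]
The terms containing $q$ are $O(A_0^2A_j^2)$ by \eqref{q}. Next, $\dot L_\zeta=F''(\zeta)[v,\cdot\,]$ and
\begin{equation}\label{leibniz}
\ip{(L_\zeta^k)^{\textstyle\cdot}f}h=\sum_{i=0}^{k-1}\ip{\dot L_\zeta L_\zeta^if}{L_\zeta^{k-1-i}h}.
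\end{equation}
For $k\le9$, \eqref{mb} and \eqref{mc} bound every summand by $CA_9\|f\|_k\|h\|_k$. For $k=10$ and $f=h=v$, the same is true of the summands with $1\le i\le8$. The two remaining summands are equal, and by \eqref{md},
\[
|\ip{F''(\zeta)[v,v]}{L_\zeta^9v}|\lesssim\|F''(\zeta)[v,v]\|_8\|v\|_{10}\lesssim A_9A_{10}^2 .
\]
Hence $|B_j|\lesssim A_9A_j^2$, and the last term of $\dot Z_j$ obeys the same bound. This proves \eqref{h1}.

Adding the two identities with the weights $1$ and $\beta/4$ gives
\[
\dot G_j=-\tfrac12\beta G_j+B_j+O\big((|\beta_s|+|\beta|A_9+A_0^2)A_j^2\big).
\]
For $j=10$ this implies \eqref{h2}. For $j=9$, let $T(U)$ be the expression obtained from $B_9$ and \eqref{leibniz} by replacing $L_\zeta$ by $L$, $F$ by $L\zeta$, and $F''(\zeta)$ by $F''(0)$. By Lemma \ref{maps}, $T$ is a bounded cubic form on $\cH^9$, and $B_9-T(U)=O(A_9^4)$. This proves \eqref{h3}.
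\end{proof}

\begin{lemma}\label{local}
Let $\beta_0\in\R$ and $\|U_0\|_{10}\le\eta$. Then \eqref{beta}--\eqref{zeta} has a unique solution with $U$ continuous in $\cH^{10}$ and $A_{10}\le2\eta$, on an interval of times $s$ whose length depends only on a bound for $|\beta_0|$. It defines a classical solution of \eqref{xi}. The inequalities \eqref{h1} and \eqref{h2} hold for it in integrated form.
\end{lemma}

\begin{proof}
Solve the Galerkin system with data $(\beta_0,\Pi_nU_0)$. By \eqref{beta}, \eqref{equiv} and \eqref{h1}, the solutions exist on a common interval of the stated length, on which $\beta$ is bounded and $A_{10}\le2\eta$. Their time derivatives are bounded in $\cH^9$. So a subsequence converges in $C(\cH^9)$, and weakly in $\cH^{10}$ at each time. The limit solves \eqref{beta}--\eqref{zeta}, and $\beta$ and $\beta_s$ converge uniformly.

Let $\zeta^1,\zeta^2$ be two solutions bounded by $2\eta$ in $\cH^{10}$, and let $d=\zeta^1-\zeta^2$. Then $F(\zeta^1)-F(\zeta^2)=\bar Ld$ with $\bar L=\int_0^1L_{\zeta^2+\tau d}\,d\tau$. This operator is symmetric and coercive on $H^1$, and by \eqref{mc} its time derivative is bounded from $H^1$ to $H^{-1}$. By \eqref{q}, $q$ is Lipschitz in the $H^1$ norm on the ball under consideration. Gronwall's inequality for $\|d_s\|^2+\ip{\bar Ld}d+|\beta^1-\beta^2|^2$ gives uniqueness.

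Along the approximating sequence, $\zeta$ converges strongly in $H^{10}$, so $L_\zeta$ converges in the operator norms of \eqref{mb}. Also $F$ and $v$ converge weakly in $H^9$ and $H^{10}$, respectively. Hence $\cE_{10}$ is lower semicontinuous along the sequence, and $Z_{10}$ converges. At the initial time both converge. So the integrated forms of \eqref{h1} and \eqref{h2} hold for the limit, starting from the initial time. By uniqueness they hold starting from any time.

The system is invariant under $(s,\beta,v)\mapsto(-s,-\beta,-v)$. Applying \eqref{h1} in both directions, we see that $\cE_{10}$ is continuous in time. With weak continuity this makes $(F,v)$ continuous in $H^9\times H^{10}$. Since $F$ is a small Lipschitz perturbation of the isomorphism $L:H^{11}\to H^9$, the function $\zeta$ is continuous in $H^{11}$. Finally, $\lambda$ and $t$ are recovered by integration, and Lemma \ref{spaces} shows that $\xi$ is classical.
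\end{proof}

\subsection{Removal of the high-frequency interactions}

The bound $|T(U)|\lesssim A_9^3$ is not enough, because Lemma \ref{angle} controls only $\int A_0\,ds$. Let $\cD(\zeta,v)=(v,-L\zeta)$. The group $e^{\tau\cD}$ is unitary on each $\cH^j$. Let $P=\mathrm{Id}-\Pi_{n_0}$ act on both components of $U$, where $n_0$ is given by Lemma \ref{freq}.

\begin{lemma}\label{normal}
There is a cubic form $\cC$ on $\cH^9$, bounded uniformly in $\delta$, with the following property. Along solutions with $|\beta|\le\eta$, the energy $\tilde G_9=G_9-\cC(U)$ equals $\frac12A_9^2(1+O(\eta))$, and
\begin{equation}\label{h4}
\Big|\frac d{ds}\tilde G_9+\frac12\beta\tilde G_9\Big|\lesssim\big(A_0+|\beta_s|+(|\beta|+A_{10})A_9\big)\,\tilde G_9 .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth function $h$ on $\R$ such that $h(\Omega)=1/(i\Omega)$ for $|\Omega|\ge c_0$ and $h(-\Omega)=\overline{h(\Omega)}$. Since $h$ and $h'$ belong to $L^2$, we have $h(\Omega)=\int\vartheta(\tau)e^{i\Omega\tau}d\tau$ for a real function $\vartheta\in L^1(\R)$. Set
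\[
\cC(U)=\int_\R\vartheta(\tau)\,T(e^{\tau\cD}PU)\,d\tau .
\]
This is a bounded cubic form on $\cH^9$. If $U$ has finitely many modes, then $T(e^{\tau\cD}PU)$ is a trigonometric polynomial in $\tau$, with frequencies $\pm\omega_i\pm\omega_j\pm\omega_l$ and $i,j,l>n_0$. By Lemma \ref{freq} these have modulus at least $c_0$. Therefore
\[
\cC'(U)[\cD U]=\int_\R\vartheta(\tau)\,\partial_\tau T(e^{\tau\cD}PU)\,d\tau=T(PU).
\]
By density this identity holds for all $U\in\cH^{10}$.

By \eqref{zeta}, \eqref{ma} and \eqref{q},
\[
\|U_s-\cD U\|_9=\big\|\tfrac12\beta v+(F-L\zeta)+q\zeta\big\|_9\lesssim(|\beta|+A_{10})A_9 .
\]
Hence $\frac d{ds}\cC(U)=T(PU)+O((|\beta|+A_{10})A_9^3)$. Moreover $U-PU$ has only $n_0$ modes, so
\[
|T(U)-T(PU)|\lesssim\|U-PU\|_9A_9^2\lesssim A_0A_9^2 .
\]
Subtracting from \eqref{h3}, and using $|\beta\,\cC(U)|\lesssim|\beta|A_9^3$, we obtain \eqref{h4}.
\end{proof}

\subsection{Conservation of the action}

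\begin{proposition}\label{action}
For every $R,\Theta\ge1$ there is $R'\ge R$ such that, for every $\kappa\in(0,1)$, there is $\eta_1\in(0,\eta]$ with the following property. Consider a solution on $0\le s\le\bar s$ with $\lambda(0)=1$ and $0<A_{10}(0)\le RA_0(0)$. Suppose that
\[
\delta+|\beta|+A_{10}\le\eta_1\ \text{ on }[0,\bar s],\qquad
\int_0^{\bar s}A_0\,ds\le\Theta,\qquad
\int_0^{\bar s}(\lambda|E|+A_0^2)\,ds\le\eta_1 .
\]
Then on $[0,\bar s]$,
\[
A_{10}\le R'A_0,\qquad (1-\kappa)\cJ\le\lambda^{1/2}H\le(1+\kappa)\cJ .
\]
\end{proposition}

\begin{proof}
By uniqueness $U$ never vanishes. By \eqref{l1}, $\int|\beta_s|\,ds\lesssim\eta_1$. Recall that $\frac d{ds}\log\lambda^{1/2}=\frac12\beta$. Thus \eqref{l3}, \eqref{N}, \eqref{h4} and \eqref{h2} give
\begin{align}
\Big|\frac d{ds}\log(\lambda^{1/2}G)\Big|&\lesssim\eta_1A_9+\lambda|E|+A_0^2,\label{a0}\\
\Big|\frac d{ds}\log(\lambda^{1/2}\tilde G_9)\Big|&\lesssim A_0+\eta_1A_9+|\beta_s|,\label{a9}\\
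\frac d{ds}\log(\lambda^{1/2}G_{10})&\le C(A_9+|\beta_s|),\label{a10}
\end{align}
the last one in integrated form. The factor $\lambda^{1/2}$ cancels in the ratios of these three quantities.

As long as $\eta_1A_9\le A_0$, \eqref{a0} and \eqref{a9} imply
\[
A_9\le R_1A_0,\qquad R_1:=CRe^{C\Theta}.
\]
We take $\eta_1\le1/(2R_1)$. Then by continuity this bound holds on all of $[0,\bar s]$, and so $\int A_9\,ds\le R_1\Theta$. Now \eqref{a0} and \eqref{a10} give
\[
A_{10}\le R'A_0,\qquad R':=CRe^{CR_1\Theta}.
\]
Finally, by \eqref{a0} the function $\log(\lambda^{1/2}G)$ varies by at most $C\eta_1(1+R_1\Theta)$. Since $G$ and $H$ both equal $\frac12A_0^2(1+O(\eta_1))$, the last assertion follows when $\eta_1$ is small enough.
\end{proof}

\section{Nonlinear bounce}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\kappa\le1/2$. By time reversal it suffices to construct the solution for $t\ge0$. Take $R'$ and $\eta_1$ from Proposition \ref{action} with $\Theta=\Theta_0$. Then fix $\beta_*>0$, a small multiple of $\eta_1$, such that the following holds: on any interval $[0,\bar s]$ on which $\delta$, $|\beta|$ and $A_{10}$ are at most $\beta_*$, Lemma \ref{angle} applies and yields the hypotheses of Proposition \ref{action}. The number $\varepsilon$ will be small in terms of $R'$ and $\beta_*$.

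\smallskip
\emph{Step 1: the slow phase.} Let $[0,s_1)$ be the maximal interval on which the solution exists with $|\beta|<\beta_*$ and $A_{10}<\beta_*$. On this interval $b$ is increasing, $\int G\,ds<\infty$, and
\begin{equation}\label{slow}
A_{10}\le R'A_0,\qquad (1-\kappa)\cJ\le\lambda^{1/2}H\le(1+\kappa)\cJ .
\end{equation}
When $\lambda\ge1$, \eqref{slow} gives $H\le2\cJ\lesssim\varepsilon^2$. When $\lambda\le1$, \eqref{energy} and $E\ge0$ give
\[
H\le\delta+E=\tfrac12\beta_0^2+H(0)\lesssim\varepsilon^2 .
\]
In both cases $A_0\lesssim\varepsilon$, and so
\begin{equation}\label{small}
A_{10}\le CR'\varepsilon<\beta_*/2 .
\end{equation}
Also $\beta\ge b(0)-CG\ge-C\varepsilon>-\beta_*/2$. By Lemma \ref{local}, either $s_1=\infty$, or $s_1<\infty$ and $\beta(s_1)=\beta_*$. Finally, \eqref{energy} and \eqref{slow} give
\begin{equation}\label{barrier}
(\delta+\lambda E)\sqrt\lambda\ge\tfrac12\cJ>0\qquad\text{on }[0,s_1).
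\end{equation}
So $\lambda$ is bounded below by a positive constant on this interval.

\smallskip
\emph{Step 2: the case $s_1=\infty$.} Since $dt=\lambda^{3/2}ds$ and $\lambda$ is bounded below, the solution exists for all $t\ge0$. Since $G$ is integrable, \eqref{loglam} holds. If $b\le0$ for all $s$, then $\lambda$ is bounded above. By \eqref{slow}, $G$ is then bounded below by a positive constant, which contradicts its integrability.

So $b$ is eventually larger than a positive constant, and $\lambda\to\infty$ by \eqref{loglam}. Then $H\to0$ by \eqref{slow}. Since $\beta$ is bounded, \eqref{energy} forces $E=0$ and $\beta\to\sqrt{2\delta}$. Here $\delta>0$ by \eqref{barrier}. Integrating $\lambda^{1/2}\lambda_t=\beta$, we get $\lambda\sim(9\delta/2)^{1/3}t^{2/3}$.

\smallskip
\emph{Step 3: the case $s_1<\infty$.} We continue the solution past $s_1$ for as long as $A_{10}\le\sqrt\varepsilon$ and $\beta$ is finite. During this time $|q-\delta|\lesssim\varepsilon$. For small $\varepsilon$, \eqref{beta} then gives
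\[
\beta\ge\beta_*,\qquad \beta_s\ge\tfrac14\beta^2 .
\]
Hence $s-s_1\le4/\beta_*$. Since $\beta_-=0$, \eqref{h1} and \eqref{small} give
\[
A_{10}(s)\le CA_{10}(s_1)\,e^{C\sqrt\varepsilon/\beta_*}\le CR'\varepsilon<\tfrac12\sqrt\varepsilon .
\]
So the continuation can stop only because $\beta\to\infty$.

This cannot happen at a finite time $t$. Indeed, $\lambda$ is increasing and $\lambda^2\lambda_{tt}=q-\delta$ is bounded. So $\lambda$ and $\lambda_t$, and with them $\beta$, are bounded on bounded intervals of $t$. The solution therefore exists for all $t\ge0$. In this phase $|H-\delta|\lesssim\varepsilon(1+\beta^2)$, so $|H-\delta|\le\beta^2/4$. By \eqref{energy}, $E>0$ and
\[
\tfrac43E\le\frac{\beta^2}\lambda=\lambda_t^2\le4E .
\]

\smallskip
\emph{Step 4: the smallest size.} We have proved global existence, (i) and (ii), and uniqueness follows from Lemma \ref{local}. Since $\lambda\to\infty$ as $t\to\pm\infty$, the minimum $\lambda_*>0$ is attained. At that time $\beta=0$, so the time belongs to the forward or the backward slow phase. There \eqref{energy} reads $H=\delta+\lambda_*E$, and (iii) follows from \eqref{slow}.
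\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{spaces}, the ratio $\|U_1\|_{10}/\|U_1\|_0$ is bounded by some $R$, uniformly for small $\delta$. Let $\varepsilon\le1$ be given by Theorem \ref{main} for this $R$ and $\kappa=1/2$. Then $\delta\le\varepsilon^2/2$. For small $\tau\ne0$, \eqref{energy} gives $E=\frac12\beta_0^2-\delta+H(0)>0$, so \eqref{hyp} holds. By (iii), $\lambda_*\to0$ as $\tau\to0$. Hence $E\lambda_*\le\delta$ for small $\tau$, and (iii) shows that $\delta\sqrt{\lambda_*}$ is comparable to $\cJ=\frac12\tau^2\|U_1\|_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Again it suffices to consider positive times. By \eqref{energy}, $E/\delta\to e_0:=\frac12p_0^2-1+j_0<0$. Fix $\bar T\ge1$. As long as $A_{10}$ is small, \eqref{energy} gives
\[
\tfrac12\beta^2+H+\lambda|E|=\delta .
\]
So $|\beta|+A_0\lesssim\sqrt\delta$. On any subinterval of $0\le s\le\bar T/\sqrt\delta$ we therefore have
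\[
\int A_0\,ds\lesssim\bar T,\qquad \int(\lambda|E|+A_0^2)\,ds\lesssim\bar T\sqrt\delta .
\]
Proposition \ref{action} applies with $\Theta=C\bar T$ and any fixed $\kappa$, once $\delta$ is small enough. It gives $A_{10}\le CR'\sqrt\delta$. By Lemma \ref{local} and continuity, the solution exists on the whole interval $0\le s\le\bar T/\sqrt\delta$, and there
\[
H=\delta j_0\lambda^{-1/2}(1+o(1)),\qquad G=H(1+o(1)).
\]
In particular $\frac12j_0^2\le\lambda\le2/|e_0|$. These bounds do not depend on $\bar T$. So for a suitable $\bar T$ the interval covers $0\le t\le T/\sqrt\delta$.

Put $\tau=\sqrt\delta\,t$ and $\mathsf p=b/\sqrt{\delta\lambda}$. By \eqref{l1}, $\lambda_\tau=\mathsf p+o(1)$. By \eqref{l2} and \eqref{energy},
\[
\mathsf p_\tau=\frac{b_s-\frac12\beta b}{\delta\lambda^2}
=\frac{\lambda E+\frac12G-\frac12\beta^2}{\delta\lambda^2}+o(1)
=-\frac1{\lambda^2}+\frac{3j_0}{2\lambda^{5/2}}+o(1).
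\]
Gronwall's inequality gives $\lambda\to\Lambda$ uniformly. The limit equation conserves
\[
\tfrac12\Lambda'^2-\Lambda^{-1}+j_0\Lambda^{-3/2}=e_0<0 .
\]
Its potential has a single well, and tends to $+\infty$ as $\Lambda\to0$ and to $0$ as $\Lambda\to\infty$. Hence $\Lambda$ is positive and periodic.
\end{proof}

\end{document}
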